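\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\bD}{\mathbf D}
\newcommand{\bU}{\mathbf U}
\newcommand{\mfa}{\mathfrak a}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[A $2D$ Green-Naghdi system with vorticity]{Derivation and justification of a $2D$ Green-Naghdi system for water waves with strong vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

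\begin{abstract}
We consider three-dimensional water waves over a flat bottom in the fully nonlinear shallow water regime $\mu\ll1$, with a horizontal vorticity of size $\mu^\alpha$. For general shear profiles, bounds uniform in $\mu$ were known only for $\alpha\geq1/2$. We prove them for every $0\leq\alpha<1/2$ and data of Gevrey class $1/(1-2\alpha)$, with no stability assumption on the shear. For $\alpha>0$, periodic examples show that this index is optimal. We also show that the Green-Naghdi equations with vorticity of Castro and Lannes are linearly ill-posed around Poiseuille flow, and we derive a variant which is uniformly well-posed, with no loss of regularity. Finally, we prove that this variant approximates the water waves equations with an error $O(\mu^{1+2\alpha})$ for every $0<\alpha\leq1/2$. For $\alpha=1/2$ this is a full justification at the Green-Naghdi precision $O(\mu^2)$, for Sobolev data.
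\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
We study a homogeneous, ideal and incompressible fluid, subject to gravity, which lies between the flat bottom $z=0$ and the free surface $z=h(t,X)$, $X\in\R^2$. The flow is not assumed to be irrotational, and the waves are not assumed to be small. We use dimensionless variables, and denote by $\mu$ the square of the ratio of the depth to the wavelength. Let $V$ and $w$ be the horizontal and vertical velocities, and let $h-z+\mu q$ be the pressure. With $\bD=\partial_t+V\cdot\nabla+w\partial_z$, the water waves equations read
\begin{equation}\label{euler}
\left\{\begin{array}{ll}
\bD V+\nabla h+\mu\nabla q=0,\quad \bD w+\partial_zq=0,\quad\nabla\cdot V+\partial_zw=0&\text{for }0<z<h,\\[1mm]
\partial_th+V\cdot\nabla h=w,\quad q=0&\text{at }z=h,\\[1mm]
w=0&\text{at }z=0.
\end{array}\right.
\end{equation}
The vertical vorticity $\curl V$ is allowed to be of order one. The horizontal vorticity is measured by
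$$
\Omega=\partial_zV-\mu\nabla w .
$$
Following Lannes \cite{L}, we say that the vorticity has \emph{strength} $\alpha$ if $\Omega=O(\delta)$ with $\delta=\mu^\alpha$. A smaller $\alpha$ means a stronger shear.

Let $v$ be the vertical average of $V$, and set $D=\partial_t+v\cdot\nabla$. Irrotational flows are described, up to $O(\mu^2)$, by the Green-Naghdi equations
\begin{equation}\label{GN}
\partial_th+\nabla\cdot(hv)=0,\qquad hDv+h\nabla h+\frac\mu3\nabla(h^2D^2h)=0;
\end{equation}
see Alvarez-Samaniego and Lannes \cite{AL}. Israwi \cite{I} showed that a modification of \eqref{GN} of size $O(\mu^2)$ can be solved in $2D$ without loss of derivatives. It relies on the smallness of $\curl v$. Duch\^ene and Israwi \cite{DI} later obtained such a result for \eqref{GN} itself.

For rotational flows, two questions arise. The first is whether the solutions of \eqref{euler} exist and stay bounded on a time interval independent of $\mu$. For $\alpha=1/2$ this was proved by Castro and Lannes \cite{CL2}, and extended to topography and other effects by M\'elinand \cite{Me} and Fradin \cite{F}. These works justify models of Saint-Venant type. They all need $\partial_zV=O(\sqrt\mu)$, and the question of going beyond this regime is raised in \cite{F}. At the other end, $\alpha=0$, one meets the hydrostatic equations. With a rigid lid these are well-posed for analytic data \cite{KTVZ}, and in Sobolev spaces for two-dimensional flows with a convex profile \cite{G1,B,MW}, but they are ill-posed in general \cite{HN}.

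The second question is whether the vertical variable can still be eliminated. Moment equations for the shear go back to Benney \cite{Be}, and closed models were proposed by Teshukov \cite{T} and by Richard and Gavrilyuk \cite{RG}. Castro and Lannes \cite{CL1} found that for $\alpha=1/2$ the hierarchy closes formally at the precision $O(\mu^2)$. To our knowledge, no Green-Naghdi model with general vorticity has been rigorously justified.

We answer both questions. As in \cite{I}, we change the model below its precision in order to obtain energy estimates. Fix an integer $K\geq3$ and set
$$
J=\big(1+(-\delta^2\Delta)^{\lfloor K/2\rfloor}\big)^{-1},\qquad u=Jv,\qquad \cL f=Df+(\nabla\cdot v)f .
$$
The unknowns are $h$, $v$, a vector $M$, and symmetric tensors $E_k$ of order $k=2,\dots,K$, all functions of $(t,X)$. The new system is
\begin{equation}\label{new}
\left\{\begin{array}{l}
\cL h=0,\\[1mm]
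hDv+h\nabla h+\frac\mu3\nabla(h^2D^2h)+J\big(\delta^2\nabla\cdot E_2+\mu\delta\,\mathcal C(M,u)\big)=0,\\[1mm]
\cL M+2(\nabla\cdot v)M+M\cdot\nabla v=0,\\[1mm]
\cL E_k+kE_k\cdot\nabla u+\delta J\nabla\cdot E_{k+1}=S_k\qquad(2\leq k\leq K),
\end{array}\right.
\end{equation}
where $E_{K+1}=0$, $\odot$ is the symmetrized tensor product, and
\begin{align*}
\mathcal C(M,u)&=\nabla\mathcal P(M,u)-2\nabla\cdot(M\odot\nabla\nabla\cdot u),\\
\mathcal P(M,u)&=-2\nabla\cdot\big((\nabla\cdot u)M+M\cdot\nabla u\big)-2M\cdot\nabla\nabla\cdot u,\\
S_2&=\frac{2\mu}{\delta}(\curl u)\,M\odot\nabla^\perp\nabla\cdot u,\qquad
S_k=\frac{k\delta}{h}E_{k-1}\odot J\nabla\cdot E_2\quad(k\geq3).
\end{align*}
It reduces to \eqref{GN} when $M$ and the $E_k$ vanish. The flat bottom system of \cite{CL1} corresponds to $\delta=\sqrt\mu$, $K=3$, $J=I$, with $S_3$ dropped and $M=h^3V^\sharp/24$. Our results are the following.

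\begin{itemize}
\item For $0\leq\alpha<1/2$, data of Gevrey class $1/(1-2\alpha)$ give solutions of \eqref{euler} which are bounded on a time interval independent of $\mu$ (Theorem \ref{th1}). The shear profile is arbitrary.
\item For $0<\alpha<1/2$, these bounds fail on the torus in every larger Gevrey class (Theorem \ref{th2}).
\item The system of \cite{CL1} is linearly ill-posed (Proposition \ref{ill}), whereas \eqref{new} is uniformly well-posed in Sobolev spaces (Theorem \ref{th3}).
\item If $0<\alpha\leq 1/2$ and $K\geq1+1/\alpha$, then \eqref{new} approximates \eqref{euler} with an error $O(\mu^{1+2\alpha})$ (Theorem \ref{th4}). This is smaller than the dispersive terms for every $\alpha>0$.
\end{itemize}

The exponent comes from the term $w\partial_zV$. The energy controls only $\sqrt\mu\,w$, while incompressibility controls $w$ at the cost of one derivative. At the frequency $\xi$, this term therefore costs $\delta\min(|\xi|,\mu^{-1/2})\leq|\xi|^{1-2\alpha}$, and a decreasing Gevrey radius absorbs such a loss. We do not consider topography, nor the longer time scales available for small amplitudes.

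\subsection{Organization of the paper}
The moment equations and the system \eqref{new} are derived in Section \ref{s2}. Section \ref{s3} contains the uniform bounds for \eqref{euler} and the proof of their optimality; it is independent of Section \ref{s2}. In Section \ref{s4} we solve \eqref{new} and compare it with \eqref{euler}.

\subsection{Notation}
The horizontal domain $\X$ is $\R^2$, except where the torus $\T^2$ is mentioned. We always assume $0<\sqrt\mu\leq\delta\leq1$. The change of variable $z=\eta:=rh(t,X)$ maps the strip $\cS=\X\times(0,1)$ onto the fluid domain, and norms of functions of $z$ are always computed on $\cS$. Single bars denote norms on $\X$ and double bars norms on $\cS$, with $\|\cdot\|=\|\cdot\|_{L^2(\cS)}$. We set
$$
\zeta=h-1,\qquad \bU=(V,\sqrt\mu\,w),\qquad \Theta=\frac{h\,\Omega}{\delta},\qquad \av f=\int_0^hf\,dz .
$$
A solution is called smooth if $\zeta$, $\bU$, $q$ and their time derivatives are continuous in time with values in every Sobolev space. Data are \emph{admissible} if $\zeta_0,\bU_0\in H^\infty$, the velocity is incompressible, and $w_0=0$ at the bottom.

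We write $a^\perp=(-a_2,a_1)$ and $\curl a=\partial_1a_2-\partial_2a_1$. For a symmetric tensor $E$, the divergence $\nabla\cdot E$ acts on one index, and $E\cdot\nabla u$ is the symmetrization of $E_{i_1\dots i_{k-1}l}\,\partial_lu_{i_k}$. Constants are independent of $\mu$ and $\delta$ unless we say otherwise.

\section{Derivation of the new Green-Naghdi model}\label{s2}

\subsection{Derivation of the moment equations}
For $\delta=\sqrt\mu$ the equations obtained here are essentially those of \cite{CL1}. We give a short derivation which is valid for all $\delta$.

\begin{definition}
A family of solutions of \eqref{euler} on $[0,T]$ is \emph{regular} of order $m$ if $h$ is uniformly bounded from below by a positive constant, and if $\zeta,\bU,\partial_t\bU,\Theta$ are bounded in $L^\infty([0,T];H^m(\cS))$. We write $f=O(\varepsilon)$ if $f/\varepsilon$ is bounded in $L^\infty([0,T];H^{m-m_0})$, where $m_0$ depends only on $K$.
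\end{definition}

Theorem \ref{th1} will provide such families. We write $V=v+\delta V^*$ and $d=\nabla\cdot v$, and define
\begin{equation}\label{mom}
\begin{gathered}
M=\tfrac12\av{z^2V^*},\qquad R_k=\av{(V^*)^{\otimes k}},\\
E_2=R_2+\frac{2\mu}{\delta}M\odot\nabla d,\qquad E_k=R_k\quad(k\geq3).
\end{gathered}
\end{equation}

\begin{lemma}\label{moments}
For a regular family one has $\cL h=0$ and, with $S_k$ computed for $J=I$,
\begin{align}
hDv+h\nabla h+\tfrac\mu3\nabla(h^2D^2h)+\delta^2\nabla\cdot E_2+\mu\delta\,\mathcal C(M,v)&=O(\mu\delta^2),\label{m1}\\
\cL M+2dM+M\cdot\nabla v&=O(\delta),\label{m2}\\
\cL E_2+2E_2\cdot\nabla v+\delta\nabla\cdot E_3-S_2&=O(\mu),\label{m3}\\
\cL E_k+kE_k\cdot\nabla v+\delta\nabla\cdot E_{k+1}-S_k&=O(\mu/\delta)\quad(3\leq k\leq K).\label{m4}
\end{align}
\end{lemma}

\begin{proof}
Incompressibility and the boundary conditions give, for every $f$,
\begin{equation}\label{avg}
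\av{\bD f}=\cL\av f+\delta\nabla\cdot\av{V^*f}.
\end{equation}
Taking $f=1$ and $f=V$, we get $\cL h=0$ and
\begin{equation}\label{exact}
hDv+h\nabla h+\delta^2\nabla\cdot R_2+\mu\nabla\av q=0 .
\end{equation}
Subtracting this from the equation for $V$ gives
\begin{equation}\label{star}
\bD V^*+V^*\cdot\nabla v=\frac\delta h\nabla\cdot R_2-\frac\mu\delta\Big(\nabla q-\frac1h\nabla\av q\Big).
\end{equation}
Since $w=-\int_0^z\nabla\cdot V$, both $w$ and $\partial_tw$ are $O(1)$, and so is $q=\int_z^h\bD w$. Moreover $\partial_zV=\Omega+\mu\nabla w=O(\delta)$, so that $V^*=O(1)$. As $\mu/\delta\leq\delta$, the right-hand side of \eqref{star} is $O(\delta)$. Hence $w=-zd+\delta w^*$, where $w^*=-\int_0^z\nabla\cdot V^*$ and $\bD w^*$ are $O(1)$. With $a=d^2-Dd=D^2h/h$, it follows that
\begin{equation}\label{q}
\bD w=za+O(\delta),\qquad q=\tfrac12a(h^2-z^2)+O(\delta).
\end{equation}

$\bullet$ \emph{The vector $M$.} Use \eqref{avg} with $f=z^2V^*/2$, together with $\bD z=w$ and \eqref{star}. Since $\av{zwV^*}=-2dM+O(\delta)$, this gives \eqref{m2}.

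$\bullet$ \emph{The momentum equation.} Using \eqref{avg} with $f=z^2/2$, we find $\av{zw}=-h^3d/3+\delta\nabla\cdot M$, that is, $\av{zw^*}=\nabla\cdot M$. Now $\av q=\av{z\bD w}=\av{\bD(zw)}-\av{w^2}$, and therefore
\begin{align*}
\av q&=\cL\big(-\tfrac13h^3d+\delta\nabla\cdot M\big)-2\delta\nabla\cdot(dM)-\tfrac13h^3d^2+2\delta d\,\nabla\cdot M+O(\delta^2)\\
&=\tfrac13h^3a+\delta\big(\cL\nabla\cdot M-2M\cdot\nabla d\big)+O(\delta^2).
\end{align*}
The identity $\cL\nabla\cdot M=\nabla\cdot(\cL M-M\cdot\nabla v)$ and \eqref{m2} show that the last bracket is $\mathcal P(M,v)+O(\delta)$. Inserting this and \eqref{mom} in \eqref{exact} gives \eqref{m1}.

$\bullet$ \emph{The tensors $E_k$.} By \eqref{avg} and \eqref{star},
\begin{multline*}
\cL R_k+kR_k\cdot\nabla v+\delta\nabla\cdot R_{k+1}\\
=\frac{k\delta}hR_{k-1}\odot\nabla\cdot R_2-\frac{k\mu}\delta\Big\langle(V^*)^{\otimes(k-1)}\odot\Big(\nabla q-\frac1h\nabla\av q\Big)\Big\rangle .
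\end{multline*}
For $k\geq3$ this gives \eqref{m4}. For $k=2$ we have $R_1=0$, and by \eqref{q} the right-hand side is $\frac{2\mu}\delta M\odot\nabla a+O(\mu)$. On the other hand,
$$
D\nabla d+\nabla d\cdot\nabla v-2d\,\nabla d=-\nabla a+(\curl v)\nabla^\perp d .
$$
Together with \eqref{m2}, this shows that $G=M\odot\nabla d$ satisfies
$$
\cL G+2G\cdot\nabla v=M\odot\big(-\nabla a+(\curl v)\nabla^\perp d\big)+O(\delta).
$$
The terms containing $\nabla a$ cancel in the equation for $E_2=R_2+\frac{2\mu}\delta G$, and \eqref{m3} follows.
\end{proof}

\subsection{Ill-posedness of the direct closure}
The system of \cite{CL1} is obtained by dropping the remainders above, as well as $S_3$ and $E_4$.

\begin{proposition}\label{ill}
Take $K=3$, $J=I$ and $S_3=0$ in \eqref{new}. Linearize around $h=1$, $v=0$ and the moments of a parallel flow $V^*=\cU(z)e_1$ with $\av\cU=0$. If
$$
27\av{\cU^3}^2>4\av{\cU^2}^3,
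$$
there is $c$ with $\operatorname{Im}c>0$ such that, for every $\xi>0$, the linearized system has a nonzero solution proportional to $e^{i\xi(x_1-\delta ct)}$.
\end{proposition}

\begin{remark}
The growth rate is proportional to the frequency, so the linearized system is ill-posed in Hadamard's sense. The condition holds for the Poiseuille profile $\cU=\frac13-(1-z)^2$, for which $\av{\cU^2}=\frac4{45}$ and $\av{\cU^3}=-\frac{16}{945}$.
\end{remark}

\begin{proof}
Consider perturbations which depend only on $(t,x_1)$, and whose only nonzero components are $v_2$, $M_2$, $E_{12}$, $E_{112}$, up to permutation of the indices. Then $d=0$ and the linearization of $\mathcal C$ vanishes. The system reduces to $\partial_tM_2+M_1\partial_1v_2=0$ and
\begin{gather*}
\partial_tv_2+\delta^2\partial_1E_{12}=0,\qquad \partial_tE_{12}+\av{\cU^2}\partial_1v_2+\delta\partial_1E_{112}=0,\\
\partial_tE_{112}+\av{\cU^3}\partial_1v_2=0 .
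\end{gather*}
Its speeds $\delta c$ solve $c^3-\av{\cU^2}c-\av{\cU^3}=0$, and this cubic has nonreal roots under our assumption.
\end{proof}

\subsection{Derivation of the new system \eqref{new}}
We insert the operator $J$ in the terms that couple $v$ and the $E_k$. Filters of this kind go back to Leray, and they were used for two-layer Green-Naghdi models in \cite{DIT}. Set
$$
\nu=\mu\delta^2+\delta^{K+1}.
$$

\begin{proposition}\label{consist}
For a regular family, $h$, $v$ and the moments \eqref{mom} solve \eqref{new} up to residuals. These are zero in the equation for $h$, $O(\nu)$ in the equation for $v$, $O(\nu/(\mu\delta))$ in the equation for $M$, and $O(\nu/\delta^k)$ in the equation for $E_k$.
\end{proposition}

\begin{proof}
The remainders in Lemma \ref{moments} have these sizes, and so does the omitted term $\delta\nabla\cdot R_{K+1}$. Since $(I-J)f=O(\delta^{K-1})$ whenever $f=O(1)$, the errors made by inserting $J$ have these sizes as well.
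\end{proof}

\begin{remark}
Like the system of \cite{CL1}, \eqref{new} conserves
$$
\frac12\int\Big(\zeta^2+h|v|^2+\frac\mu3h^3(\nabla\cdot v)^2+\delta^2\tr E_2\Big)
$$
for smooth, rapidly decaying solutions. Indeed, $J$ is self-adjoint, and an integration by parts gives $\int u\cdot\mathcal C(M,u)=\int(\curl u)\,M\cdot\nabla^\perp\nabla\cdot u$. The work of the last two terms in the equation for $v$ is then cancelled by the trace of the equation for $E_2$.
\end{remark}

\section{Mathematical analysis of the water waves equations}\label{s3}

\subsection{Preliminary results}
In this section $\partial_t$ and $\nabla$ are taken at fixed $r$, and $\partial=(\nabla,\partial_r)$. The Eulerian derivatives become
$$
\partial_z=h^{-1}\partial_r,\qquad\nabla^h=\nabla-\nabla\eta\,\partial_z,\qquad\bD=\partial_t+V\cdot\nabla+W\partial_r,
$$
where $W$ is defined by $\bD\eta=w$. With $p=\sqrt\mu\,q$ and $\nabla^h_\mu=(\sqrt\mu\,\nabla^h,\partial_z)$, the system \eqref{euler} gives
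\begin{equation}\label{flat}
\bD\bU+(\nabla h,0)+\nabla_\mu^hp=0,\qquad\nabla^h\cdot V+\partial_zw=0,
\end{equation}
and
\begin{equation}\label{mass}
\partial_th+\nabla\cdot(hV)+\partial_r(hW)=0,\qquad W|_{r=0}=W|_{r=1}=0 .
\end{equation}
In particular $\frac d{dt}\int_\cS hf=\int_\cS h\bD f$. The Taylor coefficient is $\mfa=1-\sqrt\mu\,\partial_zp|_{r=1}$.

\begin{definition}
Let $\gamma\geq1$, $\lambda\geq1$ and $6\leq N\leq\infty$. We set
$$
\rho_n=\frac{\lambda^{(n-6)_+}(n!)^\gamma}{(n+1)^{3\gamma+2}},\qquad
[f]_j=\sup_{|\beta|\leq N-j}\frac{\|\partial^\beta f\|}{\rho_{|\beta|+j}}\quad(j=0,1),
$$
and
$$
\cN_\lambda=[\zeta]_0+[\bU]_0+[\Theta]_1 .
$$
We write $[f]_1'$ when the supremum is restricted to horizontal multi-indices.
\end{definition}

For $N=\infty$ these are Gevrey norms of index $\gamma$; see \cite{KV} for the use of such norms in domains with boundary. For finite $N$ they are Sobolev norms. Until the end of Section \ref{s32}, $N$ is finite, all constants are independent of $N$, and $\X$ may be $\R^2$ or $\T^2$. We have
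\begin{equation}\label{ratio}
\rho_{n+1}\leq\lambda(n+1)^\gamma\rho_n,\qquad (n+1)\rho_n\leq
\begin{cases}C\rho_{n+1}&\text{for all }n,\\ C\lambda^{-1}\rho_{n+1}&\text{for }n\geq6.\end{cases}
\end{equation}
It follows that $[f]_1+[\partial f]_1+[f|_{r=1}]_1\leq C[f]_0$ and $\|f\|_{H^5}\leq C[f]_1$. It also follows that multiplication by $r$ and the operators $\int_0^r$, $\int_0^1$ are bounded for $[\cdot]_1$. Here and in the next lemma, $C$ depends only on $\gamma$ and $\X$.

\begin{lemma}\label{calc}
For $1\leq|\beta|=n\leq N$,
\begin{equation}\label{comm}
\sum_{\beta'\leq\beta,\ 0<|\beta'|<n}\binom\beta{\beta'}\|\partial^{\beta'}f\,\partial^{\beta-\beta'}g\|\leq Cn\rho_n[f]_1[g]_1,
\end{equation}
and $[fg]_1\leq C[f]_1[g]_1$. If $f$ depends only on $X$, the same estimates hold for horizontal $\beta$, with $[g]_1'$ and $[fg]_1'$ in place of $[g]_1$ and $[fg]_1$.
\end{lemma}

\begin{proof}
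In each term, let $j\in[1,n/2]$ be the smaller number of derivatives. We put the corresponding factor in $L^\infty$, using $H^2(\cS)\subset L^\infty$ and $j+2\leq N-1$. The binomial coefficients with $|\beta'|=j$ add up to $\binom nj$. The sum is therefore at most
$$
C[f]_1[g]_1\sum_{1\leq j\leq n/2}\binom nj\rho_{j+3}\,\rho_{n-j+1}.
$$
The powers of $\lambda$ satisfy $(j-3)_++(n-j-5)_+\leq(n-6)_+$. Since $\binom nj\geq n$ and $\gamma\geq1$,
$$
\binom nj\frac{\rho_{j+3}\,\rho_{n-j+1}}{\rho_n}\leq C\binom nj^{1-\gamma}\frac{n^\gamma}{(j+4)^2}\leq\frac{Cn}{(j+4)^2}.
$$
This proves \eqref{comm}. The product estimate follows from \eqref{comm} and \eqref{ratio}, since the two extreme terms of Leibniz' formula are bounded directly. For the last statement, use $H^2(\X)\subset L^\infty$ for each fixed $r$.
\end{proof}

We say that $f\in\cB$ if $[f]_1\leq C(A)$, where $C(A)$ may also depend on $\gamma$ and $h_{\min}$, but not on $\lambda$. We set $\nabla_\mu=(\sqrt\mu\,\nabla,\partial_r)$.

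\begin{lemma}\label{derived}
Consider a smooth solution, at a time when $\cN_\lambda\leq A$ and $h\geq h_{\min}/2$. There is $\lambda_1(A)$ such that the following holds if $\lambda\geq\lambda_1(A)$.
\begin{enumerate}
\item[(i)] The functions $h^{-1}-1$, $\nabla^h\bU$, $\partial_z\bU$, $\partial_zw$, $w$, $\delta^{-1}\partial_zV$, $\partial_th$, $W$ and $\bD\Theta$ belong to $\cB$.
\item[(ii)] $[\nabla_\mu p]_1'\leq C(A)$.
\item[(iii)] For $5\leq s\leq N-1$, $\|\nabla_\mu p\|_{H^s}+\|\partial_t\bU\|_{H^s}+\|\nabla_\mu\partial_tp\|_{H^2}\leq C(A,\lambda,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $b=h^{-1}-1$, so that $b+\zeta+\zeta b=0$ and $|b|_{H^5}\leq C(A)$. For $6\leq|\beta|=n\leq N-1$, Leibniz' formula, \eqref{comm} and \eqref{ratio} give
$$
|h\,\partial^\beta b|_2\leq C(A)\rho_{n+1}\big(1+\lambda^{-1}[b]_1\big).
$$
As $[b]_1$ is finite, $b\in\cB$ when $\lambda$ is large. Thus $\cB$ is an algebra, stable under multiplication by $r$, $h$ and $h^{-1}$, and it contains $\nabla^h\bU$ and $\partial_z\bU$. It then contains
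$$
\partial_zw=-\nabla^h\cdot V,\qquad w=\int_0^rh\,\partial_zw\,dr',\qquad
\frac{\partial_zV}\delta=\frac\Theta h+\frac{\sqrt\mu}\delta\nabla^h(\sqrt\mu\,w).
$$
Integrating \eqref{mass} in $r$ shows that $\partial_th$ and $W$ belong to $\cB$. The horizontal part of the vorticity equation is
$$
\bD\Omega_i+\Omega_i\,\partial_zw+\Omega_j\,\partial_i^hV_j+\partial_zV_j\,(\partial_j^hV_i-\partial_i^hV_j)=0 .
$$
Hence $\delta^{-1}\bD\Omega\in\cB$, and $\bD\Theta\in\cB$.

(ii) Taking the divergence in \eqref{flat}, we get $\nabla_\mu^h\cdot(\nabla_\mu^hp+(\nabla h,0))=-F$, where
$$
F=\sqrt\mu\,\big(\partial^h_iV_j\,\partial^h_jV_i+(\partial_zw)^2\big)+2\,\partial_zV\cdot\nabla^h(\sqrt\mu\,w)\in\cB .
$$
Write $\nabla_\mu^h=\mathcal J\nabla_\mu$, and set $\cA=h\mathcal J^T\mathcal J$ and $G=h\mathcal J^T(\nabla h,0)\in\cB$. Then
\begin{equation}\label{ell}
\nabla_\mu\cdot(\cA\nabla_\mu p+G)=-hF,\qquad p|_{r=1}=0,
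\end{equation}
and the vertical component of $\cA\nabla_\mu p+G$ vanishes at $r=0$. We have $\cA\geq1/C(A)$. Moreover $\cA-I$ is a polynomial of degree two in $r$, whose coefficients are functions of $X$ belonging to $\cB$. Apply a horizontal derivative $\partial^\beta$ with $|\beta|=n\leq N-1$, multiply by $\partial^\beta p$, and use Poincar\'e's inequality in $r$. This gives
$$
\|\nabla_\mu\partial^\beta p\|\leq C(A)\big(\rho_{n+1}+\|[\partial^\beta,\cA]\nabla_\mu p\|\big).
$$
For $1\leq n\leq5$, the commutator is bounded by $C(A)\|\nabla_\mu p\|_{L^2_rH^{n-1}_X}$. By induction, $\|\nabla_\mu p\|_{L^2_rH^5_X}\leq C(A)$. For $n\geq6$, the commutator is the sum of $(\partial^\beta\cA)\nabla_\mu p$ and of terms covered by \eqref{comm}. It is thus bounded by $C(A)\rho_{n+1}(1+\lambda^{-1}[\nabla_\mu p]_1')$. This proves (ii) for large $\lambda$.

(iii) Equation \eqref{ell} and the identity $\partial_r(\sqrt\mu\,\nabla p)=\sqrt\mu\,\nabla\partial_rp$ express $\partial_r\nabla_\mu p$ in terms of $\nabla\nabla_\mu p$, $\nabla_\mu p$, $F$ and $\partial G$, with no negative power of $\mu$. Starting from (ii), an induction on the number of vertical derivatives bounds $\nabla_\mu p$ in $H^s$. The bound on $\partial_t\bU$ then follows from \eqref{flat}. Finally, $\partial_tp$ solves \eqref{ell} with $hF$ and $G$ replaced by $\partial_t(hF)$ and $\partial_tG+(\partial_t\cA)\nabla_\mu p$. These are bounded in $H^4$, so the same argument applies.
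\end{proof}

\subsection{Energy estimates}\label{s32}
The relation between the size of the shear and the regularity is
\begin{equation}\label{H}
\sqrt\mu\leq\delta\leq\sqrt\mu\,\min\big(\mu^{-\frac1{2\gamma}},N\big).
\end{equation}

\begin{proposition}\label{apriori}
Let $\gamma,\lambda_0,B\geq1$ and $h_{\min}>0$. There are $A,\lambda_*,T,\mu_0>0$, depending only on these numbers and on $\X$, with the following property. Let $6\leq N<\infty$, $\mu\leq\mu_0$, and assume \eqref{H}. Consider a smooth solution of \eqref{euler} on $[0,T']$, $T'\leq T$, such that $\cN_{\lambda_0}\leq B$ and $h\geq h_{\min}$ at $t=0$. Then, on $[0,T']$,
$$
\cN_{\lambda_*}\leq A,\qquad h\geq h_{\min}/2,\qquad\mfa\geq1/2 .
$$
\end{proposition}

\begin{proof}
The constants $C_0$ below depend only on $\gamma,\lambda_0,B,h_{\min},\X$. We shall choose first $A\geq2B$, then $\lambda_1\geq\max(\lambda_0,\lambda_1(A))$, and finally $\kappa$ large and $\mu_0$ small. The constants $C$ may depend on $A$ and $\lambda_1$, but not on $\kappa$. Let $\lambda(t)=\lambda_1e^{\kappa t}$, $T=1/\kappa$ and $\lambda_*=e\lambda_1$. For $t\leq T$,
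\begin{equation}\label{gain}
\int_0^tn\rho_n(t')^2\,dt'\leq\frac7\kappa\,\rho_n(t)^2 .
\end{equation}
We work on an interval where $\cN_{\lambda(t)}\leq A$ and $h\geq h_{\min}/2$. By continuity, it is enough to improve these two bounds.

By Lemma \ref{derived}, $\partial_th$ and $\partial_t\bU$ are bounded by $C$ in $H^5$. For $\kappa$ large and $\mu_0$ small, we thus have
\begin{equation}\label{low}
h\geq\tfrac34h_{\min},\qquad|\zeta|_{H^5}+\|\bU\|_{H^5}\leq C_0,\qquad\tfrac12\leq\mfa\leq2,\qquad|\partial_t\mfa|_\infty+|\nabla\mfa|_\infty\leq C .
\end{equation}
Let $\beta$ be a horizontal multi-index with $1\leq|\beta|=n\leq N$. We write $f_\beta=\partial^\beta f$, and $f\approx g$ if the $L^2$ norm of $f-g$ is at most $Cn\rho_n$. As in \cite{MR,CL2,F}, we use Alinhac's good unknowns \cite{A},
$$
\dot f=f_\beta-\eta_\beta\,\partial_zf .
$$

$\bullet$ \emph{The spatial derivatives.} Let $f$ be $V$, $w$ or $p$, and let $g=\partial_zf$. By Lemmas \ref{calc} and \ref{derived}, $[g]_1'+\|g\|_{W^{1,\infty}}\leq C$. Differentiating $\partial_rf=hg$ and $\nabla f=\nabla^hf+g\nabla\eta$, and using \eqref{comm}, we get
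$$
\partial_rf_\beta\approx hg_\beta+h_\beta g,\qquad\nabla f_\beta\approx\partial^\beta\nabla^hf+g_\beta\nabla\eta+g\nabla\eta_\beta .
$$
Since $\eta_\beta\,\partial g\approx0$, it follows that
\begin{equation}\label{alinhac}
\partial^\beta\partial_zf\approx\partial_z\dot f,\qquad\partial^\beta\nabla^hf\approx\nabla^h\dot f .
\end{equation}

$\bullet$ \emph{The material derivative.} For $f=\bU$ or $f=\eta$, \eqref{comm} gives $\partial^\beta\bD f\approx\bD f_\beta+W_\beta\,\partial_rf$. Taking $f=\eta$, we find $w_\beta\approx\bD\eta_\beta+hW_\beta$. Since $\bD\partial_z\bU$ is bounded in $L^\infty$,
$$
\bD\dot\bU\approx\partial^\beta\bD\bU-(hW_\beta+\bD\eta_\beta)\,\partial_z\bU\approx\partial^\beta\bD\bU-w_\beta\,\partial_z\bU .
$$

$\bullet$ \emph{Estimate of $w_\beta\,\partial_z\bU$.} Its vertical component is $(\sqrt\mu\,w_\beta)\,\partial_zw\approx0$. Its horizontal component has norm at most $C\delta\|w_\beta\|$. We always have $\|w_\beta\|\leq A\mu^{-1/2}\rho_n$. If $n<N$, we also have $\|w_\beta\|\leq C\rho_{n+1}\leq Cn^\gamma\rho_n$, because $w\in\cB$. By \eqref{H},
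\begin{align*}
\delta\|w_\beta\|&\leq C\delta\,(\mu^{-1/2})^{1-1/\gamma}(n^\gamma)^{1/\gamma}\rho_n\leq Cn\rho_n&&\text{if }n<N,\\
\delta\|w_\beta\|&\leq A\delta\mu^{-1/2}\rho_n\leq An\rho_n&&\text{if }n=N .
\end{align*}
Thus $w_\beta\,\partial_z\bU\approx0$.

$\bullet$ \emph{Estimate of the horizontal derivatives.} Set $\Pi=h_\beta+\sqrt\mu\,\dot p$. Lemma \ref{derived} gives $\|\Pi\|\leq C\rho_n$, since $\sqrt\mu\,p_\beta$ is a horizontal derivative of order $n-1$ of $\nabla_\mu p$. From \eqref{flat} and the previous steps,
$$
\bD\dot\bU+(\nabla^h\Pi,\mu^{-1/2}\partial_z\Pi)\approx0,\qquad\nabla^h\cdot\dot V+\partial_z\dot w\approx0 .
$$
At $r=0$ we have $\dot w=0$. At $r=1$ we have $\Pi=\mfa h_\beta$. Applying \eqref{comm} to $V|_{r=1}$ and $\nabla h$ in the kinematic condition, we also have at $r=1$
$$
(\partial_t+V\cdot\nabla)h_\beta\approx w_\beta-V_\beta\cdot\nabla h\approx\dot w-\dot V\cdot\nabla h .
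$$
Green's formula reads
$$
\int_\cS h(\dot V\cdot\nabla^h\Pi+\dot w\,\partial_z\Pi)=\int_{r=1}\Pi\,(\dot w-\dot V\cdot\nabla h)-\int_\cS h\,\Pi\,(\nabla^h\cdot\dot V+\partial_z\dot w).
$$
Using \eqref{low} and $\|\dot\bU\|+|h_\beta|_2\leq C\rho_n$, we deduce that
$$
\frac d{dt}\Big(\int_\cS h|\dot\bU|^2+\int_\X\mfa\,h_\beta^2\Big)\leq Cn\rho_n^2 .
$$
By \eqref{gain}, $\|\dot\bU\|+|h_\beta|_2\leq C_0\rho_n$ when $\kappa$ is large. Since $\|\partial_z\bU\|_{L^\infty}\leq C_0$ by \eqref{low}, we obtain
\begin{equation}\label{hor}
\|\bU_\beta\|+|\zeta_\beta|_2\leq C_0\rho_n .
\end{equation}
This also holds for $\beta=0$, by \eqref{low}.

$\bullet$ \emph{Estimate of the vorticity.} Let now $\beta$ be any multi-index of length $n-1$, with $1\leq n\leq N$. The terms of $[\partial^\beta,V]\cdot\nabla\Theta$ and $[\partial^\beta,W]\partial_r\Theta$ occur, with larger or equal coefficients, in \eqref{comm} written for multi-indices of length $n$. Since $\bD\Theta\in\cB$, we get $\bD\Theta_\beta\approx0$. Hence $\frac d{dt}\int_\cS h|\Theta_\beta|^2\leq Cn\rho_n^2$, and $[\Theta]_1\leq C_0$ when $\kappa$ is large.

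$\bullet$ \emph{Estimate of the vertical derivatives.} We have
$$
\partial_r\bU=(\delta\Theta,0)+\sqrt\mu\,h\big(\nabla^h(\sqrt\mu\,w),\partial_zw\big),
$$
so that $[\partial_r\bU]_1\leq C_0+C\sqrt\mu\leq C_0+1$ when $\mu_0$ is small.

Together with \eqref{hor}, these bounds give $\cN_{\lambda(t)}\leq C_0'$, where $C_0'$ is independent of $A$. We choose $A=2\max(C_0',B)$. Since $\cN_\lambda$ is nonincreasing in $\lambda$, the proof is complete.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{th1}
Let $\gamma,\lambda_0,B\geq1$ and $h_{\min}>0$. There are $A,\lambda_*,T,\mu_0>0$, depending only on these numbers, with the following property. Let $6\leq N\leq\infty$, $\mu\leq\mu_0$, and assume \eqref{H}. For all admissible data on $\R^2$ with $\cN_{\lambda_0}\leq B$ and $h_0\geq h_{\min}$, the system \eqref{euler} has a unique smooth solution on $[0,T]$. It satisfies $\cN_{\lambda_*}\leq A$ and $h\geq h_{\min}/2$. These solutions form a regular family of every finite order $m\leq N-1$.
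\end{theorem}

\begin{remark}
For $\delta=\mu^\alpha$ and $0\leq\alpha<1/2$, condition \eqref{H} holds with
$$
N=\infty,\qquad\gamma=\frac1{1-2\alpha}.
$$
For $\alpha=1/2$ it holds with any finite $N$, and only Sobolev norms are involved, as in \cite{CL2}.
\end{remark}

\begin{remark}
One may take $V_0=v_0+\delta V_0^*$, where $\zeta_0$, $v_0$ and $V_0^*$ are arbitrary functions in the Gevrey class with $\inf h_0>0$, and define $w_0$ by incompressibility. No monotonicity, convexity or stability of the profile is needed.
\end{remark}

\begin{proof}
For fixed $\mu$, rescaling $t$ and $X$ by $\sqrt\mu$ turns \eqref{euler} into the free surface Euler equations with unit gravity and velocity $\bU$. We use the following result of Wang, Zhang, Zhao and Zheng \cite[Theorems 1.1 and 1.3]{WZZZ}. Let $m\geq3$ be an integer. Suppose that the initial elevation and velocity are in $H^m$, and that the initial depth and Taylor coefficient have positive lower bounds. Then there is a unique local solution, continuous in time with values in $H^m$. It can be continued in $H^m$ as long as the depth and the Taylor coefficient keep positive lower bounds, the velocity stays bounded in $W^{1,\infty}$, and the mean curvature of the surface stays bounded in $L^2\cap L^p$ for some $p>4$.

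The proof of Lemma \ref{derived}, applied to the data, gives $\mfa\geq1/2$ at $t=0$ when $\mu_0$ is small. The continuation criterion does not depend on $m$, so the local solution is smooth. Proposition \ref{apriori} controls all the quantities in this criterion up to the time $T$, and the solution therefore exists on $[0,T]$. If $N=\infty$, we apply the proposition with every finite $N\geq\max(6,\delta/\sqrt\mu)$. The last assertion follows from Lemma \ref{derived} (iii).
\end{proof}

\subsection{Optimality of the Gevrey index}
We now work on $\T^2$, where Proposition \ref{apriori} holds and where the parallel flows $h=1$, $V=\delta\,\cU(z)e_1$ are steady solutions. Shear instabilities were used to obstruct singular limits in \cite{G2,HN}, and we pass from linear to nonlinear growth by interpolation as in \cite{FSV}. This requires an eigenvalue larger than half the growth rate allowed by the energy inequality.

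\begin{lemma}\label{mode}
There are $k,\delta_0>0$ and a real polynomial $\cU$, with $|\cU'|\leq1$ on $[0,1]$, such that for $0<\delta\leq\delta_0$ the problem
\begin{equation}\label{ray}
\big((\cU-c)^2\chi'\big)'=k^2(\cU-c)^2\chi,\qquad\chi(0)=0,\qquad\chi(1)=\delta^2(\cU(1)-c)^2\chi'(1)
\end{equation}
has a nonzero solution for some $c$ in a fixed compact subset of $\{k\operatorname{Im}c>0.27\}$.
\end{lemma}

\begin{proof}
We first take $\delta=0$ and work on $[0,l]$, with $l$ a large integer. Let $\cU$ be the piecewise linear function with $\cU(j)=(-1)^j/2$ at the integers. The equation says that $\phi=(\cU-c)\chi$ is continuous, solves $\phi''=k^2\phi$ between the integers, and that the jumps at each interior integer satisfy $(\cU-c)[\phi']=[\cU']\phi$. Thus
$$
(\cU(j)-c)\,\frac{k}{\sinh k}\big(\phi(j+1)+\phi(j-1)-2\cosh k\;\phi(j)\big)=-2(-1)^j\phi(j).
$$
We try $\phi(j)=A_\pm\sin(j\pi/l)$, the sign being that of $(-1)^j$. The resulting $2\times2$ system has a nonzero solution if
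$$
k^2c^2=\frac{k^2}4-\frac{\sinh k\,(k\cosh k-\sinh k)}{\cosh^2k-\cos^2(\pi/l)} .
$$
For $k=2$, the right-hand side tends to $-4/(e^4-1)<-(0.27)^2$ as $l\to\infty$. We fix $l$ large and rescale to $[0,1]$, preserving $|\cU'|=1$ and the product $kc$.

Next, solve $\chi'=\psi/(\cU-c)^2$, $\psi'=k^2(\cU-c)^2\chi$, with $\chi(0)=0$ and $\psi(0)=1$. The function $\chi(1)-\delta^2\psi(1)$ is holomorphic in $\operatorname{Im}c>0$, and it depends continuously on $(\cU,\delta)\in C^0([0,1])\times\R$. For $\delta=0$ it is not identically zero, since $c^2\chi(1)\to\sinh k/k$ as $c\to i\infty$. By Rouch\'e's theorem, the zero found above persists for small $\delta$ when $\cU$ is replaced by a Bernstein polynomial of high degree. This replacement does not increase the Lipschitz constant.
\end{proof}

\begin{theorem}\label{th2}
Let $\X=\T^2$, $0<\alpha<1/2$, $\delta=\mu^\alpha$ and $\gamma>1/(1-2\alpha)$. There are an integer $s$, a sequence $\mu\to0$, times $t_\mu\to0$ and admissible data with the following properties.
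\begin{enumerate}
\item[(i)] With $N=\infty$ and $\lambda=2$,
$$[\zeta_0]_0+[\bU_0-(\delta\,\cU e_1,0)]_0+[\Theta_0-\cU'e_1]_1\to0 .$$
In particular $\cN_2$ is bounded at $t=0$.
\item[(ii)] Along no subsequence do these data have smooth solutions on $[0,t_\mu]$ for which $\sup_{[0,t_\mu]}\big(|\zeta|_{H^s}+\|\bU\|_{H^s}\big)$ stays bounded.
\end{enumerate}
\end{theorem}

\begin{proof}
$\bullet$ \emph{The perturbation equations.} Set
$$
V'=V-\delta\,\cU(\eta)e_1,\qquad\hat V=hV',\qquad\hat w=w-V'\cdot\nabla\eta,\qquad Z=(\zeta,\hat V,\sqrt\mu\,\hat w).
$$
Let $\Pi=\zeta+\mu q$ and $D_0=\partial_t+\delta\,\cU(r)\partial_1$. Then \eqref{euler} becomes
\begin{equation}\label{pert}
\left\{\begin{array}{l}
D_0\hat V+\delta\,\cU'\hat w\,e_1+\nabla\Pi=\mathcal R_1,\qquad\sqrt\mu\,D_0\hat w+\mu^{-1/2}\partial_r\Pi=\mathcal R_2,\\[1mm]
\nabla\cdot\hat V+\partial_r\hat w=0,\qquad\hat w|_{r=0}=0,\\[1mm]
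D_0\zeta-\hat w=\mathcal R_3\quad\text{and}\quad\Pi=\zeta\quad\text{at }r=1 .
\end{array}\right.
\end{equation}
The divergence constraint holds exactly. Each term of $\mathcal R=(\mathcal R_1,\mathcal R_2,\mathcal R_3)$ is at least quadratic in $\zeta$, $V'$, $w$, $W$, $\Pi$ and their derivatives. The derivatives which occur are of first order, except for those of $\nabla\zeta$. Time derivatives are eliminated with the equations. The data of \eqref{ell} vanish when $Z=0$, so the basic elliptic estimate gives $\|\Pi\|_{H^1}\leq C\mu^{-1}\|Z\|_{H^4}$. Hence there is an absolute constant $b\geq1$ such that
\begin{equation}\label{quad}
\|\mathcal R\|\leq C\mu^{-b}\|Z\|_{H^4}^2
\end{equation}
whenever $\|Z\|_{H^4}$ is smaller than a fixed constant. If $Z_{\rm lin}$ solves \eqref{pert} with $\mathcal R=0$, the $L^2$ energy identity gives
\begin{equation}\label{en}
\frac d{dt}\|Z-Z_{\rm lin}\|\leq\Lambda\|Z-Z_{\rm lin}\|+\|\mathcal R\|,\qquad\Lambda=\frac\delta{2\sqrt\mu}.
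\end{equation}

$\bullet$ \emph{The data.} Let $\mu=k^2/n^2$, with $n$ a large integer. With $\chi$ and $c$ as in Lemma \ref{mode}, the functions
$$
\hat w=in\delta(\cU-c)\chi,\quad\hat V=-\delta\big((\cU-c)\chi\big)'e_1,\quad\Pi=\delta^2(\cU-c)^2\chi',\quad\zeta=\chi(1),
$$
multiplied by $e^{in(x_1-\delta ct)}$, solve \eqref{pert} with $\mathcal R=0$. Choose $\theta$ with $\frac1{2\gamma}<\theta<\frac12-\alpha$, and set $\epsilon=\exp(-\mu^{-\theta})$. Let $Z_{\rm lin}$ be the real part of this solution, normalized so that
$$
\|Z_{\rm lin}(t)\|=a(t):=\epsilon e^{\sigma t},\qquad\sigma=n\delta\operatorname{Im}c>0.27\,\frac\delta{\sqrt\mu}.
$$
We define the data by $Z(0)=Z_{\rm lin}(0)$, and the time $t_\mu$ by $a(t_\mu)=\mu^{2b}$. The data are admissible, and $t_\mu\leq C\mu^{1/2-\alpha-\theta}\to0$.

The function $\chi$ is holomorphic and bounded in a fixed complex neighbourhood of $[0,1]$. Let $\tau=\mu^{-\theta}/(2n)$, which tends to $0$. The three differences in (i) extend holomorphically to a distance $\tau$ from the real domain, and are bounded there by $C\mu^{-C}\epsilon^{1/2}$. By Cauchy's estimates, their derivatives of order $j$ are bounded by
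$$
C\mu^{-C}\epsilon^{1/2}\,j!\,\tau^{-j}\leq C\mu^{-C}\epsilon^{1/2}(j!)^\gamma\exp\big((\gamma-1)\tau^{-1/(\gamma-1)}\big).
$$
Since $\gamma\theta>1/2$, we have $\tau^{-1/(\gamma-1)}=o(\mu^{-\theta})$. This proves (i).

$\bullet$ \emph{The growth.} Take $s\geq\max(81,4b+2)$, and suppose that (ii) fails. Then $Z$ is bounded in $H^{s-1}$ along a subsequence. By interpolation, $\|Z\|_{H^4}\leq C\|Z\|^{0.95}$ when $\|Z\|\leq1$. Note that $1.9\,\sigma>\Lambda$. As long as $t\leq t_\mu$ and $\|Z-Z_{\rm lin}\|\leq a/2$, \eqref{quad} and \eqref{en} give
$$
\|(Z-Z_{\rm lin})(t)\|\leq C\mu^{-b}\int_0^te^{\Lambda(t-t')}a(t')^{1.9}\,dt'\leq C\mu^{-b}a(t)^{1.9}\leq C\mu^{0.8b}a(t).
$$
For small $\mu$, the bound $\|Z-Z_{\rm lin}\|\leq a/2$ therefore holds up to $t_\mu$. Projecting on the frequencies $\pm n$, we find
$$
\|Z(t_\mu)\|_{H^{s-1}}\geq\tfrac12n^{s-1}\mu^{2b}\to\infty,
$$
which is a contradiction.
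\end{proof}

\section{Mathematical analysis of the new Green-Naghdi model}\label{s4}

\subsection{Well-posedness}

\begin{definition}
For $U=(\zeta,v,M,E_2,\dots,E_K)$ we set
$$
|U|_{X^s}=|\zeta|_{H^s}+|v|_{H^s}+\sqrt\mu\,|\nabla\cdot v|_{H^s}+|M|_{H^{s-1}}+\sum_{k=2}^K|E_k|_{H^{s-1}},
$$
and we denote by $X^s$ the corresponding space.
\end{definition}

\begin{theorem}\label{th3}
Let $K\geq3$ and $s\geq4$ be integers, and let $0<\sqrt\mu\leq\delta\leq1$. Let $U_0\in X^s$, with $h_0\geq h_{\min}>0$. There are $T,C>0$, depending only on $K$, $s$, $h_{\min}$ and an upper bound for $|U_0|_{X^s}$, such that \eqref{new} has a unique solution $U\in C([0,T];X^s)$ with $\partial_tv\in C([0,T];H^{s-1})$ and data $U_0$. It satisfies
$$
h\geq h_{\min}/2,\qquad|U|_{X^s}+|\partial_tv|_{H^{s-1}}\leq C .
$$
\end{theorem}

\begin{remark}
No condition is imposed on the moments or on $\curl v$. In the proof we view the dispersive term as the pressure associated with a constraint, as is done for \eqref{GN} in \cite{D}.
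\end{remark}

\begin{proof}
Here $C$ denotes constants depending on $K$, $s$, $|U|_{X^s}$ and $1/\inf h$. Set
$$
f=\delta^2J\nabla\cdot E_2-2\mu\delta J\nabla\cdot(M\odot\nabla\nabla\cdot u),\qquad g=\delta J\mathcal P(M,u).
$$
For $j=0,1,2$, the operator $\delta^jJ$ gains $j$ derivatives, uniformly in $\delta$. Since $\sqrt\mu\leq\delta$ and $H^{s-1}$ is an algebra,
\begin{equation}\label{force}
|f|_{H^s}+\sqrt\mu\,|g|_{H^s}\leq C .
\end{equation}
For the same reason, the last two lines of \eqref{new} have the form $D(M,E_2,\dots,E_K)=\mathcal G$ with $|\mathcal G|_{H^{s-1}}\leq C$. With $\varpi=Dh$ and $Q=\frac13h^2D\varpi+g$, the first two lines are equivalent to
\begin{equation}\label{ext}
Dh=\varpi,\qquad hDv+h\nabla h+\mu\nabla Q=-f,\qquad h^2D\varpi=3(Q-g),
\end{equation}
together with the constraint $\varpi/h+\nabla\cdot v=0$. Given \eqref{ext}, the equation $D(\varpi/h+\nabla\cdot v)=0$ is equivalent to
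\begin{equation}\label{Q}
\frac{3Q}{h^3}-\mu\nabla\cdot\frac{\nabla Q}h=\nabla\cdot\Big(\nabla h+\frac fh\Big)+\frac{3g}{h^3}+\frac{\varpi^2}{h^2}+\tr\big((\nabla v)^2\big).
\end{equation}

$\bullet$ \emph{Existence for fixed $\mu$ and $\delta$.} We drop the constraint and define $Q$ by \eqref{Q}. The function $\Pi=\mu Q+(h^2-1)/2$ solves
$$
\frac{3\Pi}{\mu h^3}-\nabla\cdot\frac{\nabla\Pi}h=\frac{3(h^2-1)}{2\mu h^3}+\nabla\cdot\frac fh+\frac{3g}{h^3}+\frac{\varpi^2}{h^2}+\tr\big((\nabla v)^2\big)\in H^{s-1}.
$$
Hence $\Pi\in H^{s+1}$, and $Dv=-(\nabla\Pi+f)/h\in H^s$. The unknown $Y=(\zeta,\varpi,v,M,E_2,\dots,E_K)$ thus solves $\partial_tY+v\cdot\nabla Y=\Phi(Y)$. For every integer $m\geq3$, the map $\Phi$ is Lipschitz on the bounded subsets of $\mathcal Y^m=(H^m)^4\times H^{m-1}\times\dots\times H^{m-1}$ on which $h$ is bounded from below. By the usual transport estimates, the iteration $\partial_tY^{j+1}+v^j\cdot\nabla Y^{j+1}=\Phi(Y^j)$ is bounded in $\mathcal Y^s$ and contracts in $\mathcal Y^{s-1}$ for a short time. This gives a unique solution, continuous with values in $\mathcal Y^s$. It can be continued while its norm and $1/\inf h$ stay bounded. The constraint holds initially by the choice of $\varpi_0$, and it is propagated.

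$\bullet$ \emph{Uniform estimates.} Multiply \eqref{Q} by $\sqrt\mu$. Its right-hand side becomes $F_1+\sqrt\mu\,\nabla\cdot F_2$, with $F_1$ and $F_2$ bounded by $C$ in $H^{s-1}$. The elliptic energy estimate and an induction on the number of derivatives give
$$
\sqrt\mu\,|Q|_{H^{s-1}}+\mu|Q|_{H^s}\leq C .
$$
In particular $|\partial_tv|_{H^{s-1}}\leq C$. Apply $\partial^\beta$, $|\beta|\leq s$, to \eqref{ext} and to the constraint. By the last estimate and \eqref{force}, the four quantities
\begin{gather*}
D\zeta_\beta+h\nabla\cdot v_\beta,\qquad Dv_\beta+\nabla\zeta_\beta+\frac\mu h\nabla Q_\beta,\\
\sqrt\mu\Big(D\varpi_\beta-\frac{3Q_\beta}{h^2}\Big),\qquad\varpi_\beta+h\nabla\cdot v_\beta
\end{gather*}
are bounded by $C$ in $L^2$. Therefore
$$
\frac12\frac d{dt}\int\Big(\zeta_\beta^2+h|v_\beta|^2+\frac\mu3h\varpi_\beta^2\Big)\leq\int\mu Q_\beta\Big(\nabla\cdot v_\beta+\frac{\varpi_\beta}h\Big)+C\leq C .
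$$
The computation is legitimate for $|\beta|=s$, because $\nabla\cdot v_\beta\in L^2$, $h\zeta_\beta+\mu Q_\beta\in H^1$, and each unknown solves a transport equation with an $L^2$ source. The transport estimate also gives $\frac d{dt}|(M,E_2,\dots,E_K)|^2_{H^{s-1}}\leq C$, and we have $|\partial_th|_\infty\leq C$. Since $\nabla\cdot v=-\varpi/h$, these energies control $|U|_{X^s}$. A continuity argument concludes the proof.
\end{proof}

\subsection{Justification of the model}

\begin{theorem}\label{th4}
Let $K\geq3$ and $s\geq0$ be integers. There is $N_0=N_0(s,K)$ with the following property. Under the assumptions of Theorem \ref{th1} with $N\geq N_0$, let $h$ and $v$ be the depth and the averaged velocity of the solution of \eqref{euler}. Let $U^{\rm GN}$ be the solution of \eqref{new} whose data are $h_0$, $v_0$ and the initial moments \eqref{mom}. There are $T,C>0$, depending only on $s,K,\gamma,\lambda_0,B,h_{\min}$, such that both solutions exist on $[0,T]$ and
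$$
|(h-h^{\rm GN})(t)|_{H^s}+|(v-v^{\rm GN})(t)|_{H^s}\leq C\,(\mu\delta^2+\delta^{K+1})\,t\qquad(0\leq t\leq T).
$$
\end{theorem}

\begin{remark}
For $\delta=\sqrt\mu$ and $K=3$, the error is $O(\mu^2t)$ and only finitely many derivatives of the data are involved. For $\delta=\mu^\alpha$ with $0<\alpha<1/2$, data of Gevrey class $1/(1-2\alpha)$ and $K\geq1+1/\alpha$, the error is $O(\mu^{1+2\alpha}t)$.
\end{remark}

\begin{proof}
By Theorems \ref{th1} and \ref{th3}, both solutions exist on a common interval $[0,T]$. Together with $\partial_th$ and $\partial_tv$, they are bounded in $H^{s_*}$, where $s_*$ is as large as we wish if $N_0$ is large. The first one solves \eqref{new} up to the residuals of Proposition \ref{consist}. Denote the differences by a tilde; they vanish at $t=0$. Set
$$
e_m=\sup_{[0,T]}\Big(|(\tilde h,\tilde v,\partial_t\tilde h,\partial_t\tilde v)|_{H^m}+\mu\delta|\tilde M|_{H^m}+\sum_{k=2}^K\delta^k|\tilde E_k|_{H^m}\Big).
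$$
We claim that, for some $\ell=\ell(K)$ and all $m\leq s_*-\ell$,
\begin{equation}\label{iter}
e_m\leq C(\nu+\delta^2e_{m+\ell}).
\end{equation}
We estimate the components one after the other, and call a term \emph{admissible} if it is bounded by the right-hand side of \eqref{iter}. Each step increases $\ell$ by a fixed amount.

The function $\mu\delta\tilde M$ solves a linear transport equation with bounded coefficients. Its source consists of a residual $O(\nu)$ and of $\mu\delta$ times terms linear in $\tilde v$ and $\nabla\tilde v$. Since $\mu\delta\leq\delta^2$, it is admissible.

Next we treat $\delta^k\tilde E_k$, for $k=K,K-1,\dots,2$. It solves a linear transport equation whose source has four kinds of terms:
\begin{itemize}
\item a residual $O(\nu)$;
\item $\delta^k$ times terms linear in $\tilde h$, $\tilde v$ and their derivatives;
\item for $k\geq3$, $\delta^{k+1}$ times terms linear in $\tilde E_{k-1}$ and $J\nabla\cdot\tilde E_2$;
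\item $\delta^{k+1}J\nabla\cdot\tilde E_{k+1}$ and, for $k=2$, a term linear in $\mu\delta\tilde M$.
\end{itemize}
The first three are admissible by the definition of $e_m$, and the last by the previous steps.

Finally, $(\tilde h,\tilde v)$ solves the difference of two Saint-Venant systems. This is a symmetrizable hyperbolic system with bounded smooth coefficients. Its source consists of a residual $O(\nu)$, of terms linear in $\delta^2\tilde E_2$, $\mu\delta\tilde M$ and their derivatives, and of terms linear in $\tilde h$, $\tilde v$, $\partial_t\tilde v$ and their derivatives with a factor at most $\delta^2$. Here we use $\mu\leq\delta^2$ and $D^2h=h(d^2-Dd)$ for the dispersive term. The source is thus admissible, and so is $(\tilde h,\tilde v)$ by the standard energy estimate. The equations then bound $\partial_t\tilde h$ and $\partial_t\tilde v$. This proves \eqref{iter}.

We iterate \eqref{iter} $j$ times, with $2j\geq K+1$, and choose $s_*\geq s+j\ell$. Since $e_{s+j\ell}\leq C$, we obtain $e_s\leq C(\nu+\delta^{2j})\leq C\nu$. Integrating the bound on $\partial_t\tilde h$ and $\partial_t\tilde v$ in time gives the result.
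\end{proof}

\end{document}
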